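\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[authoryear]{natbib}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Id}{\mathrm{I}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\davg}{\overline{\mathrm{d}}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\title[The covariance decides cutoff for log-concave diffusions]{The covariance decides cutoff from typical points\\for log-concave diffusions}
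\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study the Langevin diffusion in an arbitrary convex potential, started from a typical point of its invariant law. Its total variation distance to equilibrium obeys, up to universal constants, the same two-sided bound as for the Ornstein--Uhlenbeck process with the same covariance. If $\sigma_1^2\geq\sigma_2^2\geq\cdots$ are the covariance eigenvalues, the mixing time is therefore of order $\max_k\sigma_k^2\log(k+1)$, and cutoff occurs if and only if this quantity is much larger than $\sigma_1^2$. This is the counterpart for mixing times of the Kannan--Lov\'asz--Simonovits theorem on the spectral gap, which we use. For $\rho$-convex potentials we also locate the cutoff. Up to $O(1/\rho)$, it takes place when the mean of the process relaxes, in total variation, Wasserstein distance, relative entropy and $L^2$ alike. No rigidity, symmetry or product structure is assumed. The main tool is a dimension-free bound on the heat trace by the autocorrelation of the position. We combine it with stochastic localization of vector fields and of matrix entropy.
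\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section{Introduction and main results}

\subsection{Langevin diffusions started from a typical point}

Let $V:\R^d\to\R$ be smooth and convex, with $\dd\mu=\mathrm{e}^{-V}\dd x$ a probability measure. After a translation, $\mu$ is centered. The diffusion
\begin{equation}\label{eq:sde}
\dd X_t=-\nabla V(X_t)\dd t+\sqrt2\,\dd B_t
\end{equation}
is reversible for $\mu$. We write $\cL=\Delta-\nabla V\cdot\nabla$ for its generator, $\lambda_1$ for its spectral gap, and $P_t(x,\dd y)=p_t(x,y)\mu(\dd y)$ for its transition kernel. The potential is \emph{$\rho$-convex} when $\Hess V\geq\rho\Id$. We set
\[
\mathrm{d}_x(t)=\mathrm{d}_{\mathrm{TV}}(P_t(x,\cdot),\mu),\qquad
\davg(t)=\int\mathrm{d}_x(t)\dd\mu(x),\qquad
\tmix(\varepsilon)=\inf\{t:\davg(t)\leq\varepsilon\}.
\]
Thus $\davg(t)$ measures the distance to equilibrium from a typical deterministic point. It is also the total variation distance between $\mu\otimes\mu$ and the law of the stationary pair $(X_0,X_t)$. A sequence of such diffusions has \emph{cutoff from typical points} at times $t_n$ when, for every $\varepsilon\in(0,1)$,
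\[
\davg{}^{(n)}((1-\varepsilon)t_n)\to1\quad\text{and}\quad\davg{}^{(n)}((1+\varepsilon)t_n)\to0.
\]
Equivalently, $\mathrm{d}^{(n)}_x$ has these limits in $\mu^{(n)}$-probability.

Our results express the mixing behavior through linear observables only, namely the covariance matrix $\Sigma$ of $\mu$, with eigenvalues $\sigma_1^2\geq\cdots\geq\sigma_d^2$, and the autocorrelation
\begin{equation}\label{eq:K}
K(t)=\E_\mu\langle X_0,X_t\rangle.
\end{equation}
If $m_t(x)=\E_xX_t$, then reversibility gives $K(2t)=\int|m_t|^2\dd\mu$. The letters $c,C,C_1$ stand for positive universal constants.

\subsection{The cutoff time for uniformly convex potentials}

The heat trace
\[
Z(t)=\Tr P_t=\iint p_{t/2}(x,y)^2\dd\mu(x)\dd\mu(y)\in[1,+\infty]
\]
involves every eigenvalue of $\cL$, while $K$ involves only $d$ test functions. The first theorem says that $K$ nevertheless controls $Z$. We write $\mathrm{W}_2$ for the quadratic Wasserstein distance and $\mathrm{H}$ for the relative entropy.

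\begin{theorem}[Heat trace estimate]\label{th:trace}
If $V$ is $\rho$-convex with $\rho>0$, then for all $t\geq0$,
\begin{equation}\label{eq:trace}
\log Z(t+8/\rho)\leq\rho K(t).
\end{equation}
Consequently, for all $t\geq4/\rho$,
\begin{equation}\label{eq:chain}
\begin{aligned}
K(2t)&\leq\int\mathrm{W}_2(P_t(x,\cdot),\mu)^2\dd\mu(x)
\leq\frac2\rho\int\mathrm{H}(P_t(x,\cdot)\mid\mu)\dd\mu(x)\\
&\leq\frac2\rho\log Z(2t)\leq2K(2t-8/\rho).
\end{aligned}
\end{equation}
\end{theorem}

In other words, after a delay of $4/\rho$, the laws are on average as close as their means were.

\begin{corollary}[Location of the cutoff]\label{co:location}
Let $V$ be $\rho$-convex with $\rho>0$, and let
\begin{equation}\label{eq:tstar}
t_*=\inf\{t\geq0:K(2t)\leq1/\rho\}.
\end{equation}
Then $t_*\leq\log(d)/(2\lambda_1)$, and for $u>0$,
\[
\davg\bigl(t_*+(4+u)/\rho\bigr)\leq\mathrm{e}^{-u},
\qquad
\davg(t_*-u/\rho)\geq1-8\mathrm{e}^{-2u}\quad\text{if }u<\rho t_*.
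\]
Along any sequence with $\rho t_*\to\infty$, there is cutoff from typical points at $t_*$, with window $O(1/\rho)$. Moreover, the $\mu$-averages of $\rho\mathrm{W}_2^2$, of $\mathrm{H}$, and of $\|p_t(x,\cdot)-1\|_{L^2(\mu)}^2$ tend to $+\infty$ at time $(1-\varepsilon)t_*$ and to $0$ at time $(1+\varepsilon)t_*$.
\end{corollary}

\subsection{Mixing and cutoff for all convex potentials}

We now drop uniform convexity, and replace $K$ by the static quantity
\[
\Theta(t)=\Tr\mathrm{e}^{-t\Sigma^{-1}}=\sum_{k=1}^d\mathrm{e}^{-t/\sigma_k^2}.
\]

\begin{theorem}[Gaussian comparison]\label{th:main}
For every dimension, every convex potential and every $t>0$,
\begin{equation}\label{eq:main}
c\min\{1,\Theta(3t)\}\leq\davg(t)\leq C\,\Theta(ct).
\end{equation}
\end{theorem}

\begin{corollary}[Mixing time and characterization of cutoff]\label{co:cutoff}
Let
\[
\tau=\max_{1\leq k\leq d}\sigma_k^2\log(k+1).
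\]
\begin{enumerate}[label=(\roman*)]
\item For all $\varepsilon\in(0,1)$ we have $c_\varepsilon\tau\leq\tmix(\varepsilon)\leq C_\varepsilon\tau$, where $c_\varepsilon,C_\varepsilon>0$ depend only on $\varepsilon$.
\item A sequence of diffusions \eqref{eq:sde} with convex potentials has cutoff from typical points if and only if $\tau/\sigma_1^2\to\infty$.
\end{enumerate}
\end{corollary}

So two sequences of convex potentials with the same covariances either both have cutoff or both fail to have it. Every isotropic sequence with $d\to\infty$ has cutoff, at a time of order $\log d$. If $\sigma_k^2$ is of order $\log(k+1)^{-\alpha}$, there is cutoff at a time of order $(\log d)^{1-\alpha}$ when $0\leq\alpha<1$. When $\alpha\geq1$ the mixing time stays bounded and there is no cutoff.

\subsection{Rigidity, the product condition, and the KLS theorem}

\cite{CF} proved cutoff at time $\log(d)/(2\lambda_1)$, from the worst point of a ball of radius of order $\sqrt d$, under the rigidity assumption $\Hess V\geq\lambda_1\Id$. This extends the analysis of the Dyson--Ornstein--Uhlenbeck process by \cite{BCL}. Rigidity provides a linear eigenfunction, whose decay matches the contraction given by curvature. The estimate \eqref{eq:chain} plays the role of their two-sided Wasserstein bound. It shows that, from typical points, linear functions detect the cutoff time even when none of them is an eigenfunction. Bounding mixing times from below by such test functions is classical, see \cite{Wilson}, and our contribution is the converse. Formulas of the type $\max_k\log(k)/\lambda_k$ are familiar for processes with independent coordinates, see \cite{BLY}.

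The product condition $\lambda_1\tmix\to\infty$ implies $L^p$ cutoff for $p>1$ by \cite{CSC}. For non-negatively curved diffusions it implies total variation cutoff by \cite{Salez}; see \cite{PS} for a later criterion. In our setting, \cite[Th.~1]{Salez} states that the times $t_x(\delta)=\inf\{t:\mathrm{d}_x(t)\leq\delta\}$ satisfy, for all $x$ and $\delta\in(0,1/2)$,
\begin{equation}\label{eq:salez}
t_x(\delta)-t_x(1-\delta)\leq\frac{3}{\lambda_1\delta^3}+3\sqrt{\frac{t_x(1-\delta)}{\lambda_1\delta^3}}.
\end{equation}
This leaves the two factors of the product to be estimated. For the first one, Chafa\"i and Fathi point to the Kannan--Lov\'asz--Simonovits (KLS) conjecture. It has since been proved by \cite[Th.~1.1]{BKL}, using a criterion of Song and Zhang; see also \cite{BK}. The statement is that for a universal constant $\kappa\geq1$, every log-concave probability density satisfies
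\begin{equation}\label{eq:KLS}
\sigma_1^2\leq1/\lambda_1\leq\kappa\sigma_1^2.
\end{equation}
Corollary~\ref{co:cutoff} determines the second factor. We use \eqref{eq:KLS} for Theorem~\ref{th:main} and its corollary, but not for Theorem~\ref{th:trace} and its corollary.

The standard upper bounds see only one relaxation rate. The spectral gap, applied to an $L^2$ distance that is exponential in $d$, gives a time of order $d\sigma_1^2$. Curvature gives a time of order $\rho^{-1}\log(2+\rho\Tr\Sigma)$. For the heat trace, the comparison theorem of \cite{Milman} gives $Z(t)\leq(1-\mathrm{e}^{-\rho t})^{-d}$. Each of these can overestimate the mixing time by an unbounded factor, already for Gaussian measures.

\subsection{About the proofs}

\cite{BaK} deduced from the Bochner formula that a first eigenfunction must correlate with a linear function, and \cite{Klartag} used a quantitative form of this fact. For Theorem~\ref{th:trace} we apply the Bochner formula to all eigenfunctions at once, with weights $\mathrm{e}^{-T\lambda}$. This bounds $-(\log Z)'$ by the matrix elements of multiplication by $x$, which we then compare with $K$. The spectral measure of the coordinate functions, whose Laplace transform is $K$, was used by \cite{KL} for the thin-shell problem.

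Theorem~\ref{th:main} uses the stochastic localization of \cite{Eldan} twice. First we localize only the directions of large variance. This shows that a matrix potential of controlled trace can raise the gap of the Witten Laplacian on vector fields to any prescribed level. Together with Theorem~\ref{th:trace}, it gives a self-improving bound on $Z$ for uniformly convex potentials. Then we remove uniform convexity, by a matrix version of the entropy conservation argument of \cite{CE}. All the scales $\sigma_k^2$ are treated simultaneously, which is why the result is a maximum over scales and not a sum.

\subsection{About the cutoff time without uniform convexity}

For a general convex potential we obtain the cutoff time only up to universal factors. The following remains open.

\begin{question}
If $\tau/\sigma_1^2\to\infty$, is the cutoff always located at $\inf\{t:K(2t)\leq\sigma_1^2\}$?
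\end{question}

\section{Further comments}

\subsection{Worst initial conditions}

If $\mu(S)\geq1/2$, then
\[
\sup_{x\in S}t_x(1/2)\geq\tmix(3/4)\geq c\tau.
\]
By \eqref{eq:salez} and \eqref{eq:KLS}, the condition $\tau/\sigma_1^2\to\infty$ therefore also gives cutoff from the worst point of any bounded set $S$ of measure at least $1/2$.

The covariance cannot bound this worst-case time from above. For $V(x)=\sum_i(1+x_i^2)^{1/2}$, up to a constant, each coordinate has drift at most $1$ in absolute value. Mixing from $(\sqrt d,0,\ldots,0)$ thus takes a time at least of order $\sqrt d$, against $\log d$ for the Gaussian law with the same covariance. Some restriction to typical points is therefore necessary.

\subsection{Spectra}

In the same example, $-\cL$ is unitarily equivalent to a Schr\"odinger operator with bounded potential, so $Z(t)=\infty$ for all $t$. Hence Theorem~\ref{th:main} does not come from a comparison of eigenvalues with the Gaussian case. What we bound is the trace of the semigroup after killing a small proportion of the trajectories.

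\subsection{Convex bodies}

The upper bound in \eqref{eq:main} is obtained by weak approximation of $\mu$. The same proof applies to the diffusion that \cite{ASZ} associate with any log-concave density, including reflected Brownian motion in a convex body.

\section{Proofs}

\subsection{Preliminaries on log-concave diffusions}\label{ss:prelim}

Norms $\|\cdot\|_p$ are taken in $L^p(\mu)$. For matrices, $\|\cdot\|$ is the operator norm. We use the following standard properties of a $\rho$-convex potential with $\rho\geq0$, see \cite{BGL}.
\begin{enumerate}[label=(P\arabic*)]
\item The map $m_t$ is $\mathrm{e}^{-\rho t}$-Lipschitz, and $K(t+u)\leq\mathrm{e}^{-\lambda_1u}K(t)$ with $\lambda_1\geq\rho$.
\item A $1$-Lipschitz function has variance at most $\min(2t,1/\rho)$ under $P_t(x,\cdot)$, and $x\mapsto\mathrm{d}_x(t)$ is $(2t)^{-1/2}$-Lipschitz. These follow from the local Poincar\'e inequality and its reverse form.
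\item If $\rho>0$, then $P_{1/\rho}$ is a contraction from $L^2$ to $L^4$, and for $\|f\|_2=1$,
\[
\frac\rho2\mathrm{W}_2(f^2\mu,\mu)^2\leq\mathrm{H}(f^2\mu\mid\mu)\leq\frac2\rho\|\nabla f\|_2^2.
\]
\end{enumerate}
A dilation of space by $\sqrt s$ multiplies $\Sigma$ and all times by $s$, and divides $\rho$ by $s$. All our statements are invariant under this scaling.

Call $\mu$ \emph{regular} if all derivatives of $V$ have polynomial growth and $\Hess V$ lies between two positive multiples of $\Id$. In that case $\cL$ is essentially self-adjoint on $C_c^\infty$, and $-\cL$ has a real orthonormal eigenbasis $(\phi_a)_{a\geq0}$, with eigenvalues $0=\lambda_0<\lambda_1\leq\cdots$. The $\phi_a$ and their derivatives have polynomial growth, see \cite[Sec.~2]{BKL}. This justifies the integrations by parts below. Moreover $Z(t)<\infty$ for $t>0$, since the Schr\"odinger potential $|\nabla V|^2/4-\Delta V/2$ grows quadratically.

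\emph{It suffices to prove \eqref{eq:trace} and the upper bound in \eqref{eq:main} for regular measures.} Indeed, convolve $\mu$ with $\mathcal{N}(0,\Id/n)$, multiply by $\mathrm{e}^{-|x|^2/n}$, normalize and center. The resulting measures $\mu_n$ are regular and converge to $\mu$ weakly and in moments. If $V$ is $\rho$-convex and $\rho'<\rho$, their potentials are eventually $\rho'$-convex. By the stability theorem of \cite{ASZ}, weak convergence of log-concave measures implies convergence in law of the associated stationary diffusions, and in particular of $(X_0,X_t)$. Hence $K_n(t)\to K(t)$ and $\Theta_n(t)\to\Theta(t)$. The quantities $\davg(t)$ and $Z(2t)-1$ are the total variation distance and the $\chi^2$ divergence between the law of $(X_0,X_t)$ and $\mu\otimes\mu$. Both are weakly lower semicontinuous, so the upper bounds pass to the limit. For \eqref{eq:trace}, we finally let $\rho'\uparrow\rho$.

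\begin{lemma}[Lower bound by the mean]\label{le:lower}
If $V$ is $\rho$-convex with $\rho\geq0$, then for $t>0$,
\[
\davg(t)\geq\frac{K(2t)}{K(2t)+2\min(2t,1/\rho)+6/\lambda_1}.
\]
\end{lemma}

\begin{proof}
Put $g=|m_t|$ and $L=2\min(2t,1/\rho)+2/\lambda_1$. Fix $x$, let $\nu=P_t(x,\cdot)$, and choose a unit vector $e$ with $\langle m_t(x),e\rangle=g(x)$. For $f(y)=\langle y,e\rangle-g(x)/2$, the Cauchy--Schwarz inequality and (P2) give
\[
g(x)^2=\Bigl(\int f\dd(\nu-\mu)\Bigr)^2\leq2\mathrm{d}_x(t)\int f^2\dd(\nu+\mu)\leq\mathrm{d}_x(t)\bigl(g(x)^2+L\bigr).
\]
By Cauchy--Schwarz again,
\[
\davg(t)\geq\int\frac{g^2}{g^2+L}\dd\mu\geq\frac{K(2t)^2}{\int g^4\dd\mu+LK(2t)}.
\]
Since $g$ is $1$-Lipschitz, the Poincar\'e inequality for $g^2$ gives $\int g^4\dd\mu\leq K(2t)^2+4K(2t)/\lambda_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:trace}}

We may assume that $\mu$ is regular and $\rho=1$. Define vectors of $\R^d$ by
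\[
x_{ab}=\int x\,\phi_a\phi_b\dd\mu,\qquad D_{ab}=\int\phi_a\nabla\phi_b\dd\mu.
\]
Integration by parts gives $\lambda_ax_{ab}=D_{ba}+\int x\,(\nabla\phi_a\cdot\nabla\phi_b)\dd\mu$. Hence, with $\omega_{ab}=\lambda_a-\lambda_b$,
\begin{equation}\label{eq:comm}
D_{ba}-D_{ab}=\omega_{ab}x_{ab}.
\end{equation}
Fix $s\geq0$, and set $T=2s+8$, $\pi_a=\mathrm{e}^{-T\lambda_a}/Z(T)$ and $\mathcal{E}=\sum_a\pi_a\lambda_a=-(\log Z)'(T)$.

\emph{Step 1: the Bochner formula over the whole spectrum.} By Parseval's identity, $\sum_b|D_{ba}|^2=\lambda_a$ and $\sum_b\lambda_b|D_{ba}|^2=\int\|\Hess\phi_a\|_{\HS}^2\dd\mu$. The integrated Bochner formula thus reads
\[
\sum_b\omega_{ab}|D_{ba}|^2=\int\langle\Hess V\,\nabla\phi_a,\nabla\phi_a\rangle\dd\mu\geq\lambda_a.
\]
Multiply by $\pi_a$ and sum. The double series converges absolutely, because $\sum_b|\omega_{ab}||D_{ba}|^2\leq2\lambda_a^2$. Grouping $(a,b)$ with $(b,a)$, we get
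\[
\mathcal{E}\leq\sum_{\lambda_a>\lambda_b}\omega_{ab}\bigl(\pi_a|D_{ba}|^2-\pi_b|D_{ab}|^2\bigr).
\]
For $0<p<q$ and vectors $y,z$, one has $p|y+z|^2-q|y|^2\leq\frac{pq}{q-p}|z|^2$. With \eqref{eq:comm}, this yields
\[
\mathcal{E}\leq\sum_{\lambda_a>\lambda_b}\pi_b\frac{\omega_{ab}^3}{\mathrm{e}^{T\omega_{ab}}-1}|x_{ab}|^2.
\]
Since $\mathrm{e}^{T\omega}-1\geq\mathrm{e}^{2s\omega}(8\omega)^3/6$ for $\omega>0$, we obtain
\begin{equation}\label{eq:step1}
\mathcal{E}\leq\frac{3}{256}\sum_b\pi_b\sum_{a:\lambda_a>\lambda_b}\mathrm{e}^{-2s\omega_{ab}}|x_{ab}|^2.
\end{equation}

\emph{Step 2: comparison with the autocorrelation.} Let $y_{ab}(u)=\int m_u\phi_a\phi_b\dd\mu$, so that $y_{ab}(0)=x_{ab}$. Writing $\mathrm{D}m_u$ for the Jacobian matrix of $m_u$, integration by parts gives
\[
y_{ab}'(u)=\int m_u\cL(\phi_a\phi_b)\dd\mu=-\omega_{ab}y_{ab}(u)-2\int\phi_a\,\mathrm{D}m_u\nabla\phi_b\dd\mu.
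\]
Therefore
\[
\mathrm{e}^{-s\omega_{ab}}x_{ab}=y_{ab}(s)+2\int_0^s\mathrm{e}^{-(s-u)\omega_{ab}}\Bigl(\int\phi_a\,\mathrm{D}m_u\nabla\phi_b\dd\mu\Bigr)\dd u.
\]
Take the $\ell^2$ norm over those $a$ for which $\omega_{ab}>0$. By the Minkowski and Bessel inequalities, and $\|\mathrm{D}m_u\|\leq\mathrm{e}^{-u}$, it is at most $\|m_s\phi_b\|_2+2\sqrt{\lambda_b}$. As $m_s$ is $1$-Lipschitz, (P3) gives
\[
\|m_s\phi_b\|_2\leq\|m_s\|_2+\mathrm{W}_2(\phi_b^2\mu,\mu)\leq\sqrt{K(2s)}+2\sqrt{\lambda_b}.
\]
So the inner sum in \eqref{eq:step1} is at most $2K(2s)+32\lambda_b$.

\emph{Step 3: conclusion.} We have shown that $\mathcal{E}\leq\frac3{128}K(2s)+\frac38\mathcal{E}$. Hence $-(\log Z)'(u+8)\leq K(u)$ for all $u\geq0$. Since $Z(\infty)=1$, (P1) gives
\[
\log Z(t+8)\leq\int_t^\infty K(u)\dd u\leq K(t),
\]
which is \eqref{eq:trace}. In \eqref{eq:chain}, the first inequality holds because $\mathrm{W}_2$ dominates the distance between means. The second is (P3). The third is Jensen's inequality $\iint p_t\log p_t\leq\log\iint p_t^2$, and the last is \eqref{eq:trace}.\qed

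\subsection{Proof of Corollary~\ref{co:location}}

Since $K(0)=\Tr\Sigma\leq d/\rho$, the bound on $t_*$ follows from (P1). At time $t=t_*+(4+u)/\rho$, (P1) and \eqref{eq:trace} give $\log Z(2t)\leq\mathrm{e}^{-2u}$. Then $\davg(t)\leq\mathrm{e}^{-u}$ by \eqref{eq:chain} and Pinsker's inequality. At time $t=t_*-u/\rho>0$, (P1) gives $\rho K(2t)\geq\mathrm{e}^{2u}$, while Lemma~\ref{le:lower} gives $\davg(t)\geq\rho K(2t)/(\rho K(2t)+8)$. The remaining assertions follow from these bounds on $K$ and $Z$ and from \eqref{eq:chain}, since the average of $\|p_t(x,\cdot)-1\|_2^2$ is $Z(2t)-1$.\qed

\subsection{Preliminaries on stochastic localization}

Let $\mu$ be regular and let $\chi:(0,\infty)\to[0,1]$ be smooth. We recall the process of \cite{Eldan}, with a control as in \cite{LV} and \cite{CE}. The random probability measure
\[
\dd\mu_t(x)\propto\exp\bigl(\langle\theta_t,x\rangle-\tfrac12\langle\Lambda_tx,x\rangle\bigr)\dd\mu(x)
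\]
has mean $\bar x_t$ and covariance $\Sigma_t$. Its parameters start from $0$ and solve
\[
\dd\theta_t=\chi(\Sigma_t)\dd W_t+\chi(\Sigma_t)^2\bar x_t\dd t,\qquad\dd\Lambda_t=\chi(\Sigma_t)^2\dd t,
\]
where $W$ is a Brownian motion. Each $\mu_t$ is regular, and its centered moments have deterministic bounds. For bounded $f$, the process $\int f\dd\mu_t$ is a martingale, with differential $\int f(x)\langle x-\bar x_t,\chi(\Sigma_t)\dd W_t\rangle\dd\mu_t(x)$. Moreover,
\[
\dd\Sigma_t=\int(x-\bar x_t)^{\otimes2}\langle x-\bar x_t,\chi(\Sigma_t)\dd W_t\rangle\dd\mu_t(x)-\chi(\Sigma_t)^2\Sigma_t^2\dd t.
\]

Let $s_1,\ldots,s_d$ be the eigenvalues of $\Sigma_t$. Let $Y$ be the isotropic vector $\Sigma_t^{-1/2}(x-\bar x_t)$ under $\mu_t$, and let $\xi_{ijl}$ be its third moments in an eigenbasis of $\Sigma_t$. By \eqref{eq:KLS}, $\Var\langle MY,Y\rangle\leq4\kappa\|M\|_{\HS}^2$ for symmetric $M$. Pairing with $Y_l$ gives the well-known consequence
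\begin{equation}\label{eq:third}
\sum_{i,j}\xi_{ijl}^2\leq4\kappa\quad\text{for every }l.
\end{equation}

Let $h:[0,\infty)\to[0,1]$ be smooth and non-increasing, and put $\varphi(s)=\int_0^sh(1/y)\dd y$. The Hessian of $\Tr\varphi$ at $\Sigma_t$, in a symmetric direction $M$, equals $\sum_{i,j}\frac{\varphi'(s_i)-\varphi'(s_j)}{s_i-s_j}M_{ij}^2$. By It\^o's formula, $\Tr\varphi(\Sigma_t)$ is thus a true martingale plus the integral of the drift
\begin{equation}\label{eq:drift}
-\sum_l\chi(s_l)^2s_l^2h(1/s_l)+\frac12\sum_{i,j,l}\chi(s_l)^2s_lh_{ij}\xi_{ijl}^2,
\qquad h_{ij}=\Bigl|\frac{h(1/s_i)-h(1/s_j)}{1/s_i-1/s_j}\Bigr|.
\end{equation}
Difference quotients at equal points are read as derivatives.

\subsection{From the covariance to the heat trace}

Throughout this subsection $\mu$ is regular. Let $A=-\cL+\Hess V$ act on vector fields in $L^2(\mu;\R^d)$. It has compact resolvent, and $A\nabla f=-\nabla\cL f$. The next lemma is a weighted version of a known monotonicity property of Hodge eigenvalues on convex domains, see \cite{GS}.

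\begin{lemma}[Gap on vector fields]\label{le:hodge}
We have $A\geq\lambda_1$ on all vector fields.
\end{lemma}

\begin{proof}
Let $v$ be an eigenfield for the least eigenvalue $\ell>0$ of $A$. It is smooth, and $\alpha_{ij}=\partial_iv_j-\partial_jv_i$ belongs to $L^2(\mu)$. Differentiating $Av=\ell v$, the third derivatives of $V$ cancel, and
\[
\ell\alpha=-\cL\alpha+(\Hess V)\alpha+\alpha(\Hess V).
\]
In particular $\cL\alpha\in L^2(\mu)$, so $\alpha$ is in the domain of $\cL$. Take the scalar product with $\alpha$. The first two terms on the right are $A$ applied to the columns of $\alpha$, and they contribute at least $\ell\|\alpha\|_2^2$. The last term contributes a positive amount unless $\alpha=0$. Hence $\alpha=0$ and $v=\nabla f$, with $f\in L^2(\mu)$ by the Poincar\'e inequality. Then $\nabla(\cL f+\ell f)=0$, so $f$ is a non-constant eigenfunction up to an additive constant. Thus $\ell\geq\lambda_1$.
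\end{proof}

\begin{lemma}[Raising the gap]\label{le:raise}
Assume that $V$ is $1$-convex and $\Theta(1)\leq1$. For all $\omega\geq1$ and $R>0$, there are a measurable field $Q$ of positive semidefinite matrices and a function $w:\R^d\to[0,1]$ such that
\[
\Tr Q\leq R,\qquad\int w\dd\mu\leq\mathrm{e}^{C_1\omega}/R,\qquad A+Q+2\omega w\geq2\omega.
\]
\end{lemma}

\begin{proof}
Let $\varepsilon=1/(2\kappa\omega)$. Choose $\chi$ equal to $0$ on $(0,\varepsilon/2]$ and to $1$ on $[\varepsilon,\infty)$. Choose $h$ equal to $1$ on $[0,2/\varepsilon]$ and to $0$ on $[16\kappa/\varepsilon,\infty)$, with $|h'|\leq\varepsilon/(8\kappa)$. By \eqref{eq:third}, the drift \eqref{eq:drift} is at most
\[
\sum_l\chi(s_l)^2\Bigl(-s_l^2+\frac{\varepsilon s_l}4\Bigr)\leq-\frac{\varepsilon^2}8\Tr\chi(\Sigma_t)^2.
\]
Let $\zeta$ be the first time at which $\|\Sigma_t\|\leq\varepsilon$ or $\Tr\Lambda_t=R$. Before $\zeta$ we have $\Tr\chi(\Sigma_t)^2\geq1$, so $\zeta\leq R$. Optional stopping, $\Sigma\leq\Id$ and $\Theta(1)\leq1$ give
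\[
\frac{\varepsilon^2}8\E\Tr\Lambda_\zeta\leq\Tr\varphi(\Sigma)\leq\#\{k:\sigma_k^2>\varepsilon/(16\kappa)\}\leq\mathrm{e}^{16\kappa/\varepsilon}.
\]
On the event $E=\{\|\Sigma_\zeta\|>\varepsilon\}$ we have $\Tr\Lambda_\zeta=R$. Hence $\PP(E)\leq\mathrm{e}^{C_1\omega}/R$.

Outside $E$, the measure $\mu_\zeta$ has spectral gap at least $2\omega$ by \eqref{eq:KLS}. By Lemma~\ref{le:hodge} applied to $\mu_\zeta$, every $v\in C_c^\infty(\R^d;\R^d)$ satisfies, almost surely,
\[
\int\Bigl(\|\mathrm{D}v\|_{\HS}^2+\langle(\Hess V+\Lambda_\zeta)v,v\rangle+2\omega\mathbf{1}_E|v|^2\Bigr)\dd\mu_\zeta\geq2\omega\int|v|^2\dd\mu_\zeta.
\]
The density $f=\dd\mu_\zeta/\dd\mu$ has $\E f(x)=1$ for almost every $x$. Taking expectations proves the lemma, with $Q(x)=\E[\Lambda_\zeta f(x)]$ and $w(x)=\E[\mathbf{1}_Ef(x)]$.
\end{proof}

\begin{lemma}[The uniformly convex case]\label{le:convex}
There is a universal $T_0$ such that $Z(T_0)\leq2$ whenever $V$ is $1$-convex and $\Theta(1)\leq1$.
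\end{lemma}

\begin{proof}
Define $T$ by $Z(T)=2$. We must bound $T$, and we may assume $T>8$. The fields $v_a=\nabla\phi_a/\sqrt{\lambda_a}$, for $a\geq1$, are orthonormal and satisfy $Av_a=\lambda_av_a$. Their means are $\bar v_a=\int v_a\dd\mu=\sqrt{\lambda_a}\int x\phi_a\dd\mu$. Since $\lambda_1\geq1$,
\begin{equation}\label{eq:Kn}
K(t)\leq\sum_{a\geq1}\mathrm{e}^{-t\lambda_a}|\bar v_a|^2=t\int_1^\infty\mathrm{e}^{-t\omega}n(\omega)\dd\omega,
\quad\text{where}\quad n(\omega)=\sum_{0<\lambda_a\leq\omega}|\bar v_a|^2.
\end{equation}
By the definition of $T$, the last sum has at most $\mathrm{e}^{T\omega}$ terms. We show that it grows at a smaller exponential rate.

Fix $\omega\geq1$ and put $s=T/12$. Apply Lemma~\ref{le:raise} with $R=\mathrm{e}^{(C_1+4+4s)\omega}$, and let $\tilde A=A+Q+2\omega w$. Differentiating $u\mapsto\mathrm{e}^{u(\lambda_a-\tilde A)}v_a$ gives
\begin{equation}\label{eq:duhamel}
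v_a=\mathrm{e}^{s(\lambda_a-\tilde A)}v_a+2\omega\int_0^s\mathrm{e}^{u(\lambda_a-\tilde A)}(wv_a)\dd u+\int_0^s\mathrm{e}^{u(\lambda_a-\tilde A)}(Qv_a)\dd u.
\end{equation}
Both $A$ and $\tilde A$ are sums of $-\cL$ and a bounded positive semidefinite matrix potential. By the Trotter formula, $|\mathrm{e}^{-uA}v|$ and $|\mathrm{e}^{-u\tilde A}v|$ are therefore bounded pointwise by $P_u|v|$.

Let $0<\lambda_a\leq\omega$, so that $\tilde A-\lambda_a\geq\omega$. The first term of \eqref{eq:duhamel} has $L^2$ norm at most $\mathrm{e}^{-s\omega}$. Next, $|v_a|\leq\mathrm{e}^{\omega}P_1|v_a|$, so $\|v_a\|_4\leq\mathrm{e}^{\omega}$ by (P3). The second term thus has $L^2$ norm at most
\[
2\|wv_a\|_2\leq2\mathrm{e}^{\omega}\Bigl(\int w\dd\mu\Bigr)^{1/4}\leq2\mathrm{e}^{-s\omega}.
\]
For the third term, let $M_u(x)$ be the matrix with columns $(\mathrm{e}^{-u\tilde A}e_k)(x)$, where the $e_k$ are the constant coordinate fields. The pointwise bound gives $\|M_u(x)\|\leq1$. By self-adjointness and Bessel's inequality,
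\[
\sum_a\Bigl|\int\mathrm{e}^{-u\tilde A}(Qv_a)\dd\mu\Bigr|^2
=\sum_{a,k}\langle v_a,QM_ue_k\rangle_{L^2(\mu)}^2
\leq\int\|QM_u\|_{\HS}^2\dd\mu\leq R^2.
\]
Now take means in \eqref{eq:duhamel}, and then the $\ell^2$ norm over $a$. We find
\[
\sqrt{n(\omega)}\leq3\mathrm{e}^{(T/2-s)\omega}+R\mathrm{e}^{s\omega}\leq4\mathrm{e}^{(5T/12+C_1+4)\omega}.
\]
Theorem~\ref{th:trace} and \eqref{eq:Kn} give
\[
\log2\leq K(T-8)\leq16T\int_1^\infty\mathrm{e}^{-(T/6-2C_1-16)\omega}\dd\omega.
\]
The right-hand side tends to $0$ as $T\to\infty$. Hence $T$ is bounded by a universal constant.
\end{proof}

\subsection{Conservation of matrix entropy}\label{ss:entropy}

In this subsection $\mu$ is regular,
\[
\eta:=\Theta(1)\leq1/\mathrm{e},\qquad\text{and}\qquad r:=\frac1{12\kappa(24\kappa+2)}.
\]
In particular $\Sigma\leq\Id$. We use the localization with $\chi=1$. The potential of $\mu_t$ is then $t$-convex, so $\Sigma_t\leq\Id/t$. This process can be realized as $\theta_t=tX+B_t$, with $X\sim\mu$ independent of the Brownian motion $B$, see \cite{KP}. Then $\mu_t$ is the conditional law of $X$ given $(\theta_u)_{u\leq t}$. We write $\E_t$ for the corresponding conditional expectation. We have $X=\lim_{t\to\infty}\theta_t/t$ and $X-\bar x_t=\int_t^\infty\Sigma_u\dd W_u$.

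The first lemma uses a time-dependent spectral function of $\Sigma_t$, in the spirit of \cite{Guan}.

\begin{lemma}[Covariance along the localization]\label{le:cov}
We have
\[
\E\Tr\mathrm{e}^{-(r\Sigma_r)^{-1}}\leq2\eta
\qquad\text{and}\qquad
\E\int_0^\infty\Tr(\Sigma_t-\Id/r)_+^2\dd t\leq4\eta.
\]
\end{lemma}

\begin{proof}
Let $\varphi_\alpha(s)=\int_0^s\mathrm{e}^{-\alpha/y}\dd y$, with $\alpha=1+t/r\in[1,2]$ for $t\in[0,r]$. Here $h(y)=\mathrm{e}^{-\alpha y}$, so $h_{ij}\leq2\mathrm{e}^{-\alpha/\max(s_i,s_j)}$. Therefore $\frac12s_lh_{ij}\leq s\mathrm{e}^{-\alpha/s}$ for $s=\max(s_i,s_j,s_l)$. By \eqref{eq:third} and the symmetry of $\xi$, the second term of \eqref{eq:drift} is at most $12\kappa\sum_is_i\mathrm{e}^{-\alpha/s_i}$. Moreover, Jensen's inequality gives
\[
-\partial_\alpha\varphi_\alpha(s)=\int_{\alpha/s}^\infty\frac{\mathrm{e}^{-u}}u\dd u\geq\frac{\mathrm{e}^{-\alpha/s}}{1+\alpha/s}\geq\frac{s\mathrm{e}^{-\alpha/s}}{s+2}.
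\]
The total drift of $\Tr\varphi_{1+t/r}(\Sigma_t)$ is thus at most
\[
\sum_is_i\mathrm{e}^{-\alpha/s_i}\Bigl(12\kappa-s_i-\frac1{r(s_i+2)}\Bigr)\leq-\frac12\sum_is_i^2\mathrm{e}^{-2/s_i},
\]
as one sees by separating the cases $s_i\geq24\kappa$ and $s_i<24\kappa$. Hence
\[
\E\Tr\varphi_2(\Sigma_r)+\frac12\E\int_0^r\sum_is_i^2\mathrm{e}^{-2/s_i}\dd t\leq\Tr\varphi_1(\Sigma)\leq\eta.
\]
The first claim follows from $\varphi_2(s)\geq\frac s2\mathrm{e}^{-4/s}\geq\frac12\mathrm{e}^{-5/s}$ and $1/r\geq5$. The second follows from $(s-1/r)_+^2\leq2s^2\mathrm{e}^{-2/s}$, since its integrand vanishes for $t\geq r$.
\end{proof}

For a bounded function $F$ with values in the positive semidefinite $N\times N$ matrices, and a probability measure $\nu$, set $\nu F=\int F\dd\nu$ and
\[
\Ent_\nu(F)=\int\Tr(F\log F)\dd\nu-\Tr(\nu F\log\nu F).
\]

\begin{lemma}[Entropy conservation]\label{le:ent}
There is a function $U\geq0$ with $\int U\dd\mu\leq\eta$ such that, for every $N$ and every such $F$,
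\[
\Ent_\mu(F)\leq\mathrm{e}^4\Bigl(\E\Ent_{\mu_r}(F)+\int U\Tr F\dd\mu\Bigr).
\]
\end{lemma}

\begin{proof}
By adding $\delta\Id$ to $F$ and letting $\delta\to0$ at the end, we may assume $F\geq\delta\Id$. The Hessian of $S\mapsto\Tr S\log S$ at a positive definite matrix $S$ is the squared Hilbert norm
\[
\|G\|_S^2=\int_0^\infty\Tr\bigl(G(S+u)^{-1}G(S+u)^{-1}\bigr)\dd u
\]
on symmetric matrices. It satisfies $\|S\|_S^2=\Tr S$. By a theorem of \cite{Lieb}, the map $(S,G)\mapsto\|G\|_S^2$ is jointly convex.

The martingale $F_t=\E_tF(X)$ converges to $F(X)$. It satisfies $\dd F_t=\sum_kG_{t,k}\dd W_{t,k}$, with $G_{t,k}=\E_t[(X-\bar x_t)_kF(X)]$. By It\^o's formula,
\begin{equation}\label{eq:prod}
\Ent_{\mu_t}(F)=\frac12\int_t^\infty\E_t\Pi_u\dd u,\quad\text{where}\quad\Pi_u=\sum_k\|G_{u,k}\|_{F_u}^2.
\end{equation}
Split $\Sigma_u=\Sigma_u'+(\Sigma_u-\Id/r)_+$, and let $Y_t=\int_t^\infty(\Sigma_u-\Id/r)_+\dd W_u$. Then $\|\Sigma_u'\|\leq\gamma(u):=\min(1/r,1/u)$, and $\int_0^\infty\gamma^2=2/r$. The It\^o isometry gives
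\[
G_{t,k}=\int_t^\infty\E_t\Bigl[\sum_l(\Sigma_u')_{kl}G_{u,l}\Bigr]\dd u+\E_t[Y_{t,k}F(X)].
\]
Since $F_t=\E_tF_u=\E_tF(X)$, joint convexity and Jensen's inequality give
\begin{align*}
\sum_k\Bigl\|\E_t\sum_l(\Sigma_u')_{kl}G_{u,l}\Bigr\|_{F_t}^2&\leq\gamma(u)^2\E_t\Pi_u,\\
\sum_k\bigl\|\E_t[Y_{t,k}F(X)]\bigr\|_{F_t}^2&\leq\E_t\bigl[|Y_t|^2\Tr F(X)\bigr].
\end{align*}
By the Minkowski and Cauchy--Schwarz inequalities in $u$, and by \eqref{eq:prod},
\[
\Pi_t\leq\frac8r\Ent_{\mu_t}(F)+2\E_t\bigl[|Y_t|^2\Tr F(X)\bigr].
\]
So $\mathcal{S}(t)=\E\Ent_{\mu_t}(F)$ satisfies $\mathcal{S}'=-\frac12\E\Pi_t\geq-\frac4r\mathcal{S}-\E[|Y_t|^2\Tr F(X)]$. Gr\"onwall's lemma on $[0,r]$ gives the claim, with
\[
U(x)=\int_0^r\E\bigl[|Y_t|^2\bigm|X=x\bigr]\dd t.
\]
This function does not depend on $F$, and $\int U\dd\mu\leq4r\eta\leq\eta$ by Lemma~\ref{le:cov}.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

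\emph{Lower bound.} Choose coordinates in which $\Sigma$ is diagonal. The spectral measure of the function $x_k$ for $-\cL$ has mass $\sigma_k^2$ and first moment $1$. By Jensen's inequality and $1/u\geq\mathrm{e}^{-u}$,
\[
K(2t)\geq\sum_k\sigma_k^2\mathrm{e}^{-2t/\sigma_k^2}\geq t\,\Theta(3t).
\]
Lemma~\ref{le:lower} and \eqref{eq:KLS} now give
\begin{equation}\label{eq:lower}
\davg(t)\geq\frac{\Theta(3t)}{\Theta(3t)+4+6\kappa}\qquad\text{for }t\geq\sigma_1^2.
\end{equation}
For $t\leq\sigma_1^2$ we use $\davg(t)\geq\davg(\sigma_1^2)$ and $\Theta(3\sigma_1^2)\geq\mathrm{e}^{-3}$.

\emph{Upper bound.} By Section~\ref{ss:prelim}, we may assume that $\mu$ is regular. We prove that, for a universal $T$,
\begin{equation}\label{eq:goal}
\davg(T/2)\leq C\,\Theta(1)^{1/4}.
\end{equation}
By scaling, this gives $\davg(2Tt)\leq C\Theta(4t)^{1/4}\leq C\Theta(t)$ for all $t>0$, as required. Since $\davg\leq1$, we may assume that $\eta=\Theta(1)$ is below a small universal constant. We use the notation of Section~\ref{ss:entropy}.

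\emph{Step 1: the exceptional event.} The event $E=\{\Tr\mathrm{e}^{-(r\Sigma_r)^{-1}}>\sqrt\eta\}$ has probability at most $2\sqrt\eta$ by Lemma~\ref{le:cov}. It depends only on $\theta_r=rX+B_r$. Hence $w(x)=\PP(E\mid X=x)$ is smooth, with $\nabla w(x)=\E[\mathbf{1}_EB_r\mid X=x]$. In particular,
\begin{equation}\label{eq:w}
\int w\dd\mu\leq2\sqrt\eta\qquad\text{and}\qquad|\nabla w|^2\leq rw.
\end{equation}
Let $\varepsilon_0=\mathrm{e}^{-4}/2$, and let $\Omega$ be the non-empty open set $\{w<\varepsilon_0\}$.

Outside $E$, Lemma~\ref{le:convex} applies to $\mu_r$ after centering and dilating by $\sqrt r$. The heat trace $Z_r$ of $\mu_r$ thus satisfies $Z_r(T_0/r)\leq2$. We also have $\|\Sigma_r\|^{-1}\geq\frac r2\log(1/\eta)$, so the gap of $\mu_r$ is at least $\frac r{2\kappa}\log(1/\eta)$ by \eqref{eq:KLS}. With $T_1=(T_0+\kappa)/r$, it follows that
\begin{equation}\label{eq:Zr}
Z_r(T_1)\leq1+\sqrt\eta\quad\text{outside }E.
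\end{equation}

\emph{Step 2: a trace bound on $\Omega$.} Set $T=2\mathrm{e}^4(T_1+2/r)$ and
\[
q(f)=T\int|\nabla f|^2\dd\mu+2\mathrm{e}^4\int Uf^2\dd\mu.
\]
We claim that if $f_1,\ldots,f_N\in C_c^\infty(\Omega)$ are orthonormal in $L^2(\mu)$, then
\begin{equation}\label{eq:killed}
\log\sum_{i=1}^N\mathrm{e}^{-q(f_i)}\leq6\mathrm{e}^4\sqrt\eta.
\end{equation}
Let $(\pi_i)$ be the probability vector proportional to $(\mathrm{e}^{-q(f_i)})$. Put $\Psi=(\sqrt{\pi_i}f_i)_{i\leq N}$ and $F=\Psi\Psi^\top$. Then $\mu F=\operatorname{diag}(\pi_i)$ and $\Tr(F\log F)=|\Psi|^2\log|\Psi|^2$. As $\int|\Psi|^2\dd\mu=1$, Jensen's inequality gives
\begin{equation}\label{eq:entlow}
\Ent_\mu(F)\geq-\sum_i\pi_i\log\pi_i.
\end{equation}

We first bound $\Ent_{\mu_r}(F)$ outside $E$. Let $z=\int|\Psi|^2\dd\mu_r$. After a rotation of $\R^N$, we can write $\Psi=(\sqrt{z\pi_i'}\,g_i)_i$, where $\pi'$ is a probability vector and the $g_i$ are orthonormal in $L^2(\mu_r)$. Let $\ell_i=\int|\nabla g_i|^2\dd\mu_r$. Jensen's inequality for spectral measures gives $\sum_i\mathrm{e}^{-T_1\ell_i}\leq Z_r(T_1)$. The Gibbs inequality and \eqref{eq:Zr} then give $-\sum_i\pi_i'\log\pi_i'\leq T_1\sum_i\pi_i'\ell_i+\sqrt\eta$. In other words,
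\[
-\Tr(\mu_rF\log\mu_rF)\leq T_1\int\|\mathrm{D}\Psi\|_{\HS}^2\dd\mu_r+z\sqrt\eta-z\log z.
\]
The logarithmic Sobolev inequality for $\mu_r$, applied to $|\Psi|$, gives
\[
\int|\Psi|^2\log|\Psi|^2\dd\mu_r\leq z\log z+\frac2r\int\|\mathrm{D}\Psi\|_{\HS}^2\dd\mu_r.
\]
Adding these inequalities and using $\E\mu_r=\mu$, we obtain
\begin{equation}\label{eq:good}
\E[\mathbf{1}_{E^c}\Ent_{\mu_r}(F)]\leq(T_1+2/r)\int\|\mathrm{D}\Psi\|_{\HS}^2\dd\mu+\sqrt\eta.
\end{equation}

On $E$, we use the matrix relative entropy $\mathcal{D}(S\|S')=\Tr(S\log S-S\log S'-S+S')$, which is non-negative by Klein's inequality. Let $J(x)=\mathcal{D}(F(x)\|\mu F)$. For every probability measure $\nu$,
\[
\int J\dd\nu=\Ent_\nu(F)+\mathcal{D}(\nu F\|\mu F)\geq\Ent_\nu(F),
\]
with equality for $\nu=\mu$. Outside $\Omega$ we have $F=0$, and thus $J=1$. Therefore
\begin{equation}\label{eq:bad}
\E[\mathbf{1}_E\Ent_{\mu_r}(F)]\leq\E[\mathbf{1}_EJ(X)]=\int wJ\dd\mu\leq\varepsilon_0\Ent_\mu(F)+2\sqrt\eta.
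\end{equation}
Insert \eqref{eq:good} and \eqref{eq:bad} in Lemma~\ref{le:ent}. Since $\mathrm{e}^4\varepsilon_0=1/2$, we get
\[
\Ent_\mu(F)\leq\sum_i\pi_iq(f_i)+6\mathrm{e}^4\sqrt\eta.
\]
By \eqref{eq:entlow} and the choice of $\pi$, this proves \eqref{eq:killed}.

\emph{Step 3: back to total variation.} Let $\mathcal{H}$ be the self-adjoint operator on $L^2(\Omega,\mu)$ associated with the closure of $q$ on $C_c^\infty(\Omega)$. Its semigroup is that of the diffusion run at speed $T$, killed at rate $2\mathrm{e}^4U$ and upon leaving $\Omega$. So $\mathrm{e}^{-\mathcal{H}/2}$ has a kernel $\tilde p$ with respect to $\mu$, extended by $0$ outside $\Omega\times\Omega$, such that $0\leq\tilde p\leq p_{T/2}$. The form domain embeds compactly in $L^2(\mu)$, so $\mathcal{H}$ has discrete spectrum. Approximating finitely many eigenfunctions in the form norm, \eqref{eq:killed} gives
\[
\iint\tilde p^{\,2}\dd\mu\dd\mu=\Tr\mathrm{e}^{-\mathcal{H}}\leq1+C\sqrt\eta.
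\]
The function $g=(1-2w/\varepsilon_0)_+$ is Lipschitz, takes values in $[0,1]$, and has its closed support inside $\Omega$. By truncation and mollification, it belongs to the form domain. From \eqref{eq:w} and $\int U\dd\mu\leq\eta$, we have $\|g\|_2^2\geq1-C\sqrt\eta$ and $q(g)\leq C\sqrt\eta$. Hence
\[
\iint\tilde p\,\dd\mu\dd\mu\geq\langle g,\mathrm{e}^{-\mathcal{H}/2}g\rangle\geq\|g\|_2^2-\tfrac12q(g)\geq1-C\sqrt\eta.
\]
The last two displays give $\iint(\tilde p-1)^2\dd\mu\dd\mu\leq C\sqrt\eta$. Finally,
\[
\davg(T/2)=\iint(1-p_{T/2})_+\dd\mu\dd\mu\leq\iint|1-\tilde p|\dd\mu\dd\mu\leq C\eta^{1/4},
\]
which is \eqref{eq:goal}.\qed

\subsection{Proof of Corollary~\ref{co:cutoff}}

\emph{Mixing time.} We have $\Theta(L\tau)\leq\sum_{k\geq1}(k+1)^{-L}$, which tends to $0$ as $L\to\infty$. The upper bound in (i) thus follows from Theorem~\ref{th:main}.

For the lower bound, let $e$ be a unit eigenvector of $\Sigma$ for $\sigma_1^2$. At stationarity, $\E\langle X_t-X_0,e\rangle^2\leq2t$. The law of $\langle X_0,e\rangle$ is log-concave, so its density is at most $1/\sigma_1$. Testing on the set $\{(x,y):|\langle x-y,e\rangle|\leq\delta\sigma_1\}$ gives
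\[
\davg(t)\geq1-\frac{2t}{\delta^2\sigma_1^2}-2\delta\quad\text{for all }\delta>0.
\]
Hence $\tmix(\varepsilon)\geq c_\varepsilon\sigma_1^2$. It remains to treat the case $\tau\geq L\sigma_1^2$, where $L\geq6$ may be chosen in terms of $\varepsilon$. Let $k$ attain the maximum defining $\tau$. Then $\log(k+1)\geq L$ and $\Theta(\tau/2)\geq k/\sqrt{k+1}$. For $L$ large enough, \eqref{eq:lower} gives $\davg(\tau/6)>\varepsilon$.

\emph{Necessity.} Suppose that there is cutoff at times $t_n$, and that $\tau/\sigma_1^2$ is bounded along a subsequence. By (i), $t_n/\sigma_1^2$ is bounded along it as well. Then $\davg(3t_n/2)\geq c\,\mathrm{e}^{-9t_n/(2\sigma_1^2)}$ does not tend to $0$, a contradiction.

\emph{Sufficiency.} Suppose that $\tau/\sigma_1^2\to\infty$, and let $t_n=\tmix(1/2)$. By (i) and \eqref{eq:KLS}, $\lambda_1t_n\to\infty$. By (P2) and the Poincar\'e inequality, $x\mapsto\mathrm{d}_x(t)$ has variance at most $1/(2\lambda_1t)$ under $\mu$. Given $\varepsilon\in(0,1)$, we can therefore choose points $x_n$ such that $\mathrm{d}_{x_n}-\davg\to0$ at the four times $(1\pm\varepsilon)t_n$ and $(1\pm\varepsilon/2)t_n$. For fixed $\delta\in(0,1/2)$ and large $n$, it follows that
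\[
t_{x_n}(\delta)\geq(1-\varepsilon/2)t_n\qquad\text{and}\qquad t_{x_n}(1-\delta)\leq(1+\varepsilon/2)t_n.
\]
By \eqref{eq:salez}, these two times differ by $o(t_n)$. So eventually $\mathrm{d}_{x_n}((1-\varepsilon)t_n)\geq1-\delta$ and $\mathrm{d}_{x_n}((1+\varepsilon)t_n)\leq\delta$. As $\delta$ is arbitrary, $\davg((1-\varepsilon)t_n)\to1$ and $\davg((1+\varepsilon)t_n)\to0$.\qed

\begin{thebibliography}{99}\footnotesize

\bibitem[Ambrosio et~al.(2009)]{ASZ} L.~Ambrosio, G.~Savar\'e and L.~Zambotti. Existence and stability for Fokker--Planck equations with log-concave reference measure. \emph{Probab. Theory Related Fields} 145 (2009), 517--564.

\bibitem[Bakry et~al.(2014)]{BGL} D.~Bakry, I.~Gentil and M.~Ledoux. \emph{Analysis and geometry of Markov diffusion operators}. Springer, 2014.

\bibitem[Balasubramanian and Kasiviswanathan(2026)]{BK} K.~Balasubramanian and S.~Kasiviswanathan. A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures. arXiv:2610.07728.

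\bibitem[Barrera et~al.(2006)]{BLY} J.~Barrera, B.~Lachaud and B.~Ycart. Cut-off for $n$-tuples of exponentially converging processes. \emph{Stochastic Process. Appl.} 116 (2006).

\bibitem[Barthe and Klartag(2020)]{BaK} F.~Barthe and B.~Klartag. Spectral gaps, symmetries and log-concave perturbations. \emph{Bull. Hellenic Math. Soc.} 64 (2020).

\bibitem[Bizeul et~al.(2026)]{BKL} P.~Bizeul, B.~Klartag and J.~Lehec. Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture. arXiv:2610.05474.

\bibitem[Boursier et~al.(2023)]{BCL} J.~Boursier, D.~Chafa\"i and C.~Labb\'e. Universal cutoff for Dyson Ornstein Uhlenbeck process. \emph{Probab. Theory Related Fields} 185 (2023).

\bibitem[Chafa\"i and Fathi(2025)]{CF} D.~Chafa\"i and M.~Fathi. On cutoff via rigidity for high-dimensional curved diffusions. \emph{C. R. Math.} 363 (2025), 1103--1121.

\bibitem[Chen and Eldan(2022)]{CE} Y.~Chen and R.~Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. \emph{Proc. FOCS}, 2022.

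\bibitem[Chen and Saloff-Coste(2008)]{CSC} G.-Y.~Chen and L.~Saloff-Coste. The cutoff phenomenon for ergodic Markov processes. \emph{Electron. J. Probab.} 13 (2008).

\bibitem[Eldan(2013)]{Eldan} R.~Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23 (2013).

\bibitem[Guan(2024)]{Guan} Q.~Guan. A note on Bourgain's slicing problem. arXiv:2412.09075.

\bibitem[Guerini and Savo(2004)]{GS} P.~Guerini and A.~Savo. Eigenvalue and gap estimates for the Laplacian acting on $p$-forms. \emph{Trans. Amer. Math. Soc.} 356 (2004).

\bibitem[Klartag(2023)]{Klartag} B.~Klartag. Logarithmic bounds for isoperimetry and slices of convex sets. arXiv:2303.14938.

\bibitem[Klartag and Lehec(2022)]{KL} B.~Klartag and J.~Lehec. Bourgain's slicing problem and KLS isoperimetry up to polylog. \emph{Geom. Funct. Anal.} 32 (2022).

\bibitem[Klartag and Putterman(2021)]{KP} B.~Klartag and E.~Putterman. Spectral monotonicity under Gaussian convolution. arXiv:2107.09496.

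\bibitem[Lee and Vempala(2024)]{LV} Y.~T.~Lee and S.~Vempala. Eldan's stochastic localization and the KLS conjecture: isoperimetry, concentration and mixing. \emph{Ann. of Math.} 199 (2024).

\bibitem[Lieb(1973)]{Lieb} E.~H.~Lieb. Convex trace functions and the Wigner--Yanase--Dyson conjecture. \emph{Adv. Math.} 11 (1973).

\bibitem[Milman(2018)]{Milman} E.~Milman. Spectral estimates, contractions and hypercontractivity. \emph{J. Spectr. Theory} 8 (2018).

\bibitem[Pedrotti and Salez(2026)]{PS} F.~Pedrotti and J.~Salez. The local product condition implies cutoff. arXiv:2607.05345.

\bibitem[Salez(2025)]{Salez} J.~Salez. Cutoff for non-negatively curved diffusions. arXiv:2501.01304.

\bibitem[Wilson(2004)]{Wilson} D.~B.~Wilson. Mixing times of lozenge tiling and card shuffling Markov chains. \emph{Ann. Appl. Probab.} 14 (2004).

\end{thebibliography}

\end{document}
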